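\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\Cna}{\mathcal C_{\rm na}}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\title[Cartan subalgebras and $C_0$ representations]{Cartan subalgebras and cocycles into $C_0$ representations, without weak amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

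\begin{document}

\begin{abstract}
Let $\G$ be a countable group with an unbounded cocycle into a non-amenable $C_0$ representation. We show that the crossed product of any free ergodic weakly compact action of $\G$, for instance a profinite one, has a unique Cartan subalgebra up to unitary conjugacy, and that $L\G$ has no Cartan subalgebra when $\G$ is ICC. We assume no approximation property of $\G$ and no rate of decay for the matrix coefficients.

When $\G$ does not have the Haagerup property, we also show that the crossed product of every free ergodic probability measure preserving action has a unique group-measure space Cartan subalgebra. The first result removes the restriction on the Cartan subalgebra from a theorem of J. Peterson in the weakly compact case. The second removes its restriction on the action.
\end{abstract}

\maketitle

\section{Introduction}

A free ergodic probability measure preserving (p.m.p.) action $\G\curvearrowright X$ of a countable group gives rise to a II$_1$ factor $L^\infty(X)\rtimes\G$, in which $L^\infty(X)$ is a Cartan subalgebra, that is, a regular maximal abelian subalgebra. By Singer's theorem \cite{Si55}, this inclusion carries exactly the information of the orbit equivalence relation. Passing from $W^*$ equivalence to orbit equivalence is therefore a matter of showing that $L^\infty(X)$ is the only Cartan subalgebra. It is even enough to have uniqueness among the \emph{group-measure space} Cartan subalgebras, those which come from a free action of some group.

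We consider these uniqueness problems for the following groups.

\begin{defn}
As in \cite{Pe10}, $\CC$ denotes the class of countable groups having an unbounded cocycle into a $C_0$ orthogonal representation $\pi$. We write $\Cna$ for the subclass where $\pi$ can be taken non-amenable in the sense of Bekka \cite{Be90}, meaning that $\pi\otimes\overline\pi$ has no almost invariant vectors.
\end{defn}

Every group in $\CC$ without the Haagerup property belongs to $\Cna$, since $\pi\otimes\overline\pi$ is again $C_0$.

Peterson \cite[Theorem 1.2]{Pe10} proved uniqueness of the group-measure space Cartan subalgebra when $\G\in\CC$ fails the Haagerup property and the action has the ``Haagerup property from below'', as profinite actions do. Chifan and Peterson \cite{CP13} treated all actions of the groups in $\CC$ which contain a non-amenable subgroup with relative property (T); see also Vaes \cite{Va13}. Ioana \cite{Io12a,Io12b} treated rigid actions and compact actions when $\beta_1^{(2)}(\G)>0$.

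For arbitrary Cartan subalgebras, the method of Ozawa and Popa \cite{OP10a,OP10b} relies on weak compactness of the action of the normalizer, which is obtained from weak amenability of $\G$. The closest result to ours is that of Popa and Vaes \cite[Theorem 1.2]{PV14}, which gives uniqueness for all free ergodic p.m.p.\ actions of the \emph{weakly amenable} groups in $\Cna$. Without weak amenability there are results for amalgamated free products \cite{Io15}, for Cartan subalgebras assumed to be weakly compact \cite{BIP21}, and recently for Bernoulli actions \cite{Zh26}.

Our first two theorems apply to the whole class $\Cna$ and to all Cartan subalgebras.

\begin{thm}[Unique Cartan subalgebra]\label{thm:cartan}
Let $\G\in\Cna$ and let $\G\curvearrowright X$ be a free ergodic p.m.p.\ action which is weakly compact, for instance profinite or compact. Then every Cartan subalgebra of $L^\infty(X)\rtimes\G$ is unitarily conjugate to $L^\infty(X)$.
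\end{thm}

\begin{thm}\label{thm:nocartan}
If $\G\in\Cna$ is ICC, then $L\G$ has no diffuse regular abelian subalgebra. Neither $L\G$ nor $L\G\ovt R$ has a Cartan subalgebra, where $R$ is the hyperfinite {\rm II}$_1$ factor.
\end{thm}

The third theorem shows that the hypothesis on the action in Peterson's theorem is unnecessary. It also replaces the relative property (T) hypothesis of \cite{CP13} by the failure of the Haagerup property.

\begin{thm}[Arbitrary actions]\label{thm:gms}
Suppose that $\G\in\CC$ does not have the Haagerup property. Then for every free ergodic p.m.p.\ action $\G\curvearrowright X$, every group-measure space Cartan subalgebra of $L^\infty(X)\rtimes\G$ is unitarily conjugate to $L^\infty(X)$. In particular, any free p.m.p.\ action which is $W^*$ equivalent to $\G\curvearrowright X$ is orbit equivalent to it.
\end{thm}

The natural common strengthening would be Theorem \ref{thm:cartan} for arbitrary actions. We do not prove this. Weak compactness of the action is used only to obtain estimate \eqref{eq:small} below.

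To prove Theorems \ref{thm:cartan} and \ref{thm:nocartan}, we take a long random product of normalizers of a regular abelian subalgebra $A$, approximate its letters by finite Fourier sums, and insert centered functions of a Gaussian field at regular intervals. This gives a word $W$. We then measure how much two fine partitions of $A$ still commute after one is conjugated by $W$. The cocycle and H\"older's inequality give a lower bound with a very small exponential rate. The $C_0$ property and spectral gap give an upper bound with a larger rate. Each insertion contributes a small factor, which is why no rate of mixing is needed.

The upper bound uses a cluster expansion of the kind introduced by Glimm, Jaffe and Spencer \cite{GJS73}, counted as in Battle and Federbush \cite{BF84}. The proof of Theorem \ref{thm:gms} combines the transfer of rigidity of Popa and Vaes \cite{PV10} with a count of relations of length eight in $\G$. In both proofs the use of fourth moments is modelled on Gowers' uniformity norms \cite{Go01}.

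\section{Preliminaries}

Throughout, $\pi:\G\to\mathcal O(\KK)$ is a non-amenable $C_0$ representation and $b:\G\to\KK$ is an unbounded cocycle. We fix a trace preserving action on a separable tracial von Neumann algebra $B$ such that $M=B\rtimes\G$ is a II$_1$ factor.

We write $M_0$ for the algebraic crossed product and $\mathfrak A$ for its norm closure. For $F\subset\G$, $P_F$ is the orthogonal projection onto the Fourier modes in $F$. The letter $A$ denotes a regular abelian von Neumann subalgebra of $M$, and $\NN$ its unitary normalizer. We write $A\preceq B$ if a corner of $A$ embeds into $B$ inside $M$ in the sense of Popa \cite{Po06b}.

Random elements take finitely many values, and $\E$ is the average over them. It never denotes integration over a Gaussian space.

\subsection{The Gaussian deformation}

For a Euclidean space $V$, let $Z_V$ be the probability space generated by centered Gaussian variables $X_v(\xi)$, bilinear in $v\in V$ and $\xi\in\KK$, with covariance $\langle v,v'\rangle\langle\xi,\xi'\rangle$. The group $\G$ acts on $Z_V$ through $\pi$, and we put $M_V=(L^\infty(Z_V)\ovt B)\rtimes\G$. We call $X_v$ the field in direction $v$.

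Let $\widetilde M=M_\R$, $Z=Z_\R$ and $X=X_1$. The action on $Z$ is mixing. Following \cite{PS12,Si11}, we define trace preserving embeddings $\alpha_t:M\to\widetilde M$ by
\[
\alpha_t(yu_\g)=e^{itX(b(\g))}yu_\g\qquad(y\in B),
\]
and set $\delta_t=(1-E_M)\alpha_t$. Comparing Fourier multipliers shows that $\|\alpha_t(y)-y\|_2$ decreases to $0$ as $t\downarrow0$, and that
\begin{equation}\label{eq:trans}
\|\alpha_t(y)-y\|_2\le\sqrt2\,\|\delta_t(y)\|_2 .
\end{equation}
The same holds for vectors $y\in L^2M\otimes\ell^2$. A bounded set of such vectors is {\bf rigid} if $\alpha_t\to\id$ uniformly on it. It is {\bf tight} if $P_F\to\id$ uniformly on it as the finite set $F$ increases to $\G$.

The following is due to Peterson; see \cite[Theorem 2.5]{Pe10}, \cite[Theorem 2.5]{CP13}, and \cite{Va13} for the version with $\alpha_t$.

\begin{thm}\label{thm:rigid}
If $A\not\preceq B$ and $\UU(A)$ is rigid, then the unit ball of $\NN''=M$ is rigid. Since $b$ is unbounded, it follows that $\UU(A)$ can be rigid only if $A\preceq B$.
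\end{thm}

\subsection{Spectral gap}

By \cite{Be90}, $\pi\otimes\rho$ has no almost invariant vectors for any unitary representation $\rho$. Taking direct sums of the $\rho$'s, we see that one finite set $S_0\subset\G$ and one constant $\kappa>0$ witness this for all $\rho$. We say that a Hilbert $\mathfrak A$-bimodule, not necessarily normal, is {\bf gapped} if
\begin{equation}\label{eq:gap}
\sum_{\g\in S_0}\|u_\g\xi u_\g^*-\xi\|^2\ge\kappa\|\xi\|^2\quad\text{for all }\xi .
\end{equation}
This is the case whenever $\g\mapsto\Ad u_\g$ is contained in some $\pi\otimes\rho$.

\begin{lem}\label{lem:letters}
For each $\eps>0$ there is a random pair $(s,x)\in\NN\times(M_0)_1$, with the same law as $(s^*,x^*)$, such that $\|s-x\|_2\le\eps$ and
\[
\|\E\,x\xi x^*\|\le\tfrac23\|\xi\|
\]
for every vector $\xi$ in every gapped bimodule.
\end{lem}

\begin{proof}
Let $\mathfrak C$ be the completion of $\mathfrak A\odot\mathfrak A^{\rm op}$ for the supremum of the norms given by gapped bimodules. Condition \eqref{eq:gap} says that a certain element of $\mathfrak C$ is positive, so all representations of $\mathfrak C$ are gapped. Write $\overline x=(x^*)^{\rm op}$, and let $\Omega$ be the set of pairs $(s,x)\in\NN\times(M_0)_1$ with $\|s-x\|_2\le\eps$.

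We claim that $\inf_\Omega\operatorname{Re}\varphi(x\otimes\overline x)\le0$ for every state $\varphi$ of $\mathfrak C$. Let $(\HH,\xi)$ be its GNS bimodule. Both actions extend normally to $\mathfrak A^{**}$. Let $z\in\mathfrak A^{**}$ be the central projection with $z\mathfrak A^{**}=M$, and put $\xi_0=z\xi z$.

The normal $M$-bimodule $z\HH z$ is gapped, so it has no non-zero central vector. As $\NN''=M$, it has no non-zero $\Ad\NN$-invariant vector either. Thus $0$ is in the closed convex hull of $\{s\xi_0s^*:s\in\NN\}$, and $\inf_s\operatorname{Re}\langle s\xi_0s^*,\xi_0\rangle\le0$.

Given $s$, Kaplansky's theorem provides a net $x_i\in(M_0)_1$ converging $*$-strongly to $s\oplus0\in\mathfrak A^{**}$. Then $\|x_i-s\|_2\to0$ and $\varphi(x_i\otimes\overline x_i)\to\langle s\xi_0s^*,\xi_0\rangle$. This proves the claim.

By the Hahn--Banach theorem, some convex combination of the elements
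\[
\operatorname{Re}(x\otimes\overline x)=\tfrac12(x\otimes\overline x+x^*\otimes\overline{x^*}),\qquad (s,x)\in\Omega,
\]
is at most $1/3$. Averaging it with $1\otimes1$ gives an element between $0$ and $2/3$, and the coefficients define the required law.
\end{proof}

\subsection{Weakly compact actions}

A p.m.p.\ action $\G\curvearrowright X$ is {\bf weakly compact} \cite[Definition 3.1]{OP10a} if there is a net $\eta_i\in L^2(X\times X)_+$ such that both marginals of $\eta_i^2$ equal $1$, the net is asymptotically invariant under the diagonal action, and $\|(f\otimes1-1\otimes f)\eta_i\|_2\to0$ for $f\in L^\infty(X)$. Compact actions are weakly compact \cite[Proposition 3.2]{OP10a}. We will use only the following consequence, which is a quantitative relative of Peterson's Haagerup property from below.

\begin{defn}
The inclusion $B\subset M$ is {\bf ultracontractive from below} if there is a net of completely positive contractions $\Psi:M\to M$, converging pointwise to the identity in $\|\cdot\|_2$, such that for each $\Psi$ there is $C_\Psi<\infty$ with
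\[
E_B(\Psi(y))\le C_\Psi\,\tau(y)1\qquad(y\in M_+).
\]
\end{defn}

\begin{examp}\label{ex:wc}
This holds for $B=\C$, with $\Psi=\id$. It holds for $R\subset R\ovt L\G$, using the expectations onto $\mathbb M_{2^k}(\C)\otimes L\G$.

It also holds for weakly compact actions. Let $j_1,j_2$ be the two embeddings of $M$ into $L^\infty(X\times X)\rtimes\G$. Replace $\eta_i$ by $\min(\eta_i,C_i)$, with $C_i$ so large that the error tends to $0$ in $L^2$, and set
\[
\Psi_i(y)=j_2^{-1}E_{j_2(M)}(\eta_i\,j_1(y)\,\eta_i).
\]
These maps are subunital and subtracial. They converge to the identity on each $fu_\g$, hence on $M$, and we may take $C_{\Psi_i}=C_i^2$.
\end{examp}

\subsection{Moments}

\begin{lem}\label{lem:moment}
Let $S$ be a self-adjoint contraction and $0<a<1$. If $\langle1_{(a,1]}(S)\xi,\xi'\rangle\ne0$, then $|\langle S^k\xi,\xi'\rangle|>a^k$ for infinitely many $k$.
\end{lem}

\begin{proof}
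Otherwise $z\mapsto\langle(z-S)^{-1}\xi,\xi'\rangle$ extends holomorphically to $\{|z|>a\}$. By Stieltjes inversion, the spectral measure of $(\xi,\xi')$ then vanishes on $(a,1]$.
\end{proof}

\section{A decay estimate for random words}

Fix a random element $x$ as in Lemma \ref{lem:letters}. Independent copies of $x$ will be called {\bf letters}. Let $D$ be the size of a finite set containing the Fourier supports of all values of $x$.

Fix also a unit vector $\eta\in\KK$, and let $X_1,X_2,X_3$ be the coordinate fields of $M_{\R^3}$. A {\bf marker} is an element $h(X_1(\eta),X_2(\eta),X_3(\eta))$, where $h$ is a real trigonometric polynomial (with arbitrary frequencies) such that $h$ and all its partial derivatives are bounded by $2$. Let $E^{(j)}$ be the conditional expectation which integrates out the field $X_j$.

For integers $T,m\ge1$ we consider pairs of words
\[
W_a=w_0f_{a,1}w_1f_{a,2}\cdots f_{a,m}w_m\qquad(a=1,2).
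\]
Here the $f_{a,k}$ are non-random markers, and each $w_k$ is a product of letters and of non-random unitaries $u_\g$. There are $T$ letters in each of $w_0$ and $w_m$, and $2T$ in every other $w_k$. The $n=2Tm$ letters are independent, and the two words use the same $w_k$.

\begin{lem}\label{lem:decay}
Given $T$ and $C$, the following holds for all large $m$. Let $j\in\{1,2,3\}$, and suppose that $E^{(j)}(f_{1,k})=0$ for at least $m/2$ values of $k$. Let $c\in(M)_1$ be a random element, independent of the letters, with
\[
\E\|E_B(cu_\g^*)\|_2^2\le C^2(2D^2)^{-2n}\qquad(\g\in\G).
\]
Then
\[
\big(\E\|E^{(j)}(W_1^*cW_2)\|_2^2\big)^{1/2}\le(8e^4)^m(2/3)^{n/32}.
\]
\end{lem}

\begin{proof}
Write $G=X_j$.

\emph{Step 1: Interpolation.}
A \emph{monomial} of $W_1^*cW_2$ is obtained by selecting one Fourier component of $c$ and of each of the $2n$ occurrences of a letter. For a marker position $\mu=(a,k)$, let $\g_\mu$ be the product of the group elements to its left in the monomial. Moving the marker to the far left replaces $\eta$ by $\eta_\mu=\pi(\g_\mu)\eta$.

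A \emph{line} is a pair of positions $(a,i),(a',l)$ with $i<l$. We say that it \emph{crosses the cuts} $i,\dots,l-1$. For $\sigma\in[0,1]^{m-1}$, choose unit vectors $v_1,\dots,v_m$ in a new copy of $\R^m$ with
\[
\langle v_i,v_l\rangle=\sigma_i\cdots\sigma_{l-1}\qquad(i<l).
\]
For a finite list $\ell$ of lines, define $Y_\ell(\sigma)$ by modifying $W_1^*cW_2$ as follows.
\begin{itemize}
\item Replace $G$ by $X_{v_k}$ in the two markers of index $k$.
\item Differentiate each marker in this variable once for each line ending there.
\item Multiply each monomial by $\prod_{(\mu,\nu)\in\ell}\langle\eta_\mu,\eta_\nu\rangle$.
\end{itemize}
Let $\Phi_\ell(\sigma)$ be the result of integrating out all the $X_{v_k}$ in $Y_\ell(\sigma)$. We have to estimate $\Phi_\emptyset(1,\dots,1)$.

The derivative of a Gaussian integral with respect to a covariance is the integral of the corresponding mixed second derivative. Hence, at points with $\sigma_{k+1}=\dots=\sigma_{m-1}=1$,
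\begin{equation}\label{eq:der}
\partial_{\sigma_k}\Phi_\ell=\sum_{i\le k<l}\ \sum_{a,a'}\sigma_i\cdots\sigma_{k-1}\,\Phi_{\ell+((a,i),(a',l))}.
\end{equation}

\emph{Step 2: Expansion.}
Begin at cut $1$, with no lines and all parameters equal to $1$. At cut $k$ write
\[
\Phi_\ell|_{\sigma_k=1}=\Phi_\ell|_{\sigma_k=0}+\int_0^1\partial_{\sigma_k}\Phi_\ell\,d\sigma_k
\]
and use \eqref{eq:der}. In the first term, continue at cut $k+1$. In a term with a new line from index $i$ to index $l$, continue at cut $l$. Stop on reaching $m$.

This expresses $\Phi_\emptyset(1,\dots,1)$ as an integral of terms $\Phi_\ell(\sigma)$ against a non-random positive measure. In a term of non-zero weight, each cut $k$ either is crossed by a line, or has $\sigma_k=0$ and is not crossed.

We claim that the measure has mass at most $(2e^4)^m$. Put $\Theta_k=4\sum_{i\le k}\sigma_i\cdots\sigma_{k-1}$. We show by downward induction that the mass generated from cut $k$ onwards is at most $e^{\Theta_k}(2e^4)^{m-k}$. This is clear for $k=m$. On passing from $k$ to $l$ we have $\Theta_l=4(l-k)+\sigma_k\Theta_k$, so the mass is at most
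\[
(2e^4)^{m-k}\Big(\frac12+\sum_{l>k}2^{k-l}\int_0^1\Theta_ke^{\sigma_k\Theta_k}\,d\sigma_k\Big)\le e^{\Theta_k}(2e^4)^{m-k}.
\]
As $\Theta_1=4$, the claim follows. By Minkowski's inequality it remains to show, for every term, that
\begin{equation}\label{eq:term}
(\E\|\Phi_\ell(\sigma)\|_2^2)^{1/2}\le4^m(2/3)^{n/32}.
\end{equation}
Let $q$ be the number of crossed cuts.

\emph{Step 3: Terms with $q<m/8$.}
At least $m/4$ indices $k$ satisfy $E^{(j)}(f_{1,k})=0$ and are not adjacent to a crossed cut. For such $k$, no line ends at index $k$, and $X_{v_k}$ is independent of all the other fields. In a monomial, integrating out $X_{v_k}$ therefore involves only the two markers of index $k$. The result vanishes when the covariance $\langle\eta_{(1,k)},\eta_{(2,k)}\rangle$ is zero, and its derivative in this covariance is bounded by $4$. So it is bounded by $4|\langle\eta_{(1,k)},\eta_{(2,k)}\rangle|$.

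Let $\phi=(2D^2)^{-8T}$. The set $F=\{\g:|\langle\pi(\g)\eta,\eta\rangle|>\phi\}$ is finite and independent of $m$. Fix the Fourier modes of the letters, which can be done in at most $D^{2n}$ ways. The monomials coming from different Fourier modes $\g$ of $c$ are then orthogonal. Apart from at most $m|F|$ values of $\g$, we have $|\langle\eta_{(1,k)},\eta_{(2,k)}\rangle|\le\phi$ for all $k$. Since Fourier coefficients of letters are contractions,
\begin{align*}
(\E\|\Phi_\ell(\sigma)\|_2^2)^{1/2}
&\le4^mD^{2n}\big(\phi^{m/4}+(m|F|)^{1/2}C(2D^2)^{-n}\big)\\
&=4^m2^{-n}\big(1+C(m|F|)^{1/2}\big).
\end{align*}
This gives \eqref{eq:term} for large $m$.

\emph{Step 4: Terms with $q\ge m/8$.}
Let $N$ be the Gaussian crossed product containing $Y_\ell(\sigma)$, and complexify $\KK$. For a finite set $L$, let $\Delta_L:N\to N\ovt\mathcal B(\KK^{\otimes L})$ be the normal homomorphism $yu_\g\mapsto yu_\g\otimes\pi(\g)^{\otimes L}$. We write $\Delta$ when $|L|=1$.

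We build $Y_\ell(\sigma)$ from $c$ outwards. A line from index $i$ to index $l$ is opened on reaching the markers of index $i$, and closed on reaching those of index $l$. Call it a \emph{left line} if its closing end is in $W_1^*$, and a \emph{right line} otherwise. When $L$ and $R$ are the sets of open left and right lines, we keep a random operator
\[
Y\in N\ovt\mathcal B(\KK^{\otimes R},\KK^{\otimes L}).
\]
We start from $Y=c$ and use the following operations, viewing $\eta$ as an operator $\C\to\KK$.
\begin{enumerate}
\item A letter or group unitary $y$ acts by $Y\mapsto\Delta_L(y)^*Y\Delta_R(y)$.
\item A pair of (differentiated) markers acts by multiplication on the two sides.
\item A left line opened on the left acts by $Y\mapsto Y\otimes\eta$. A right line opened on the right acts by $Y\mapsto Y\otimes\eta^*$.
\item A left line opened on the right acts by $Y\mapsto\Delta(Y)\eta$. A right line opened on the left acts by $Y\mapsto\eta^*\Delta(Y)$. Here $\Delta$ is applied to the leg $N$.
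\item A left line is closed by multiplying its leg by $\eta^*$ on the left. A right line is closed by multiplying its leg by $\eta$ on the right.
\end{enumerate}
On a monomial, each line contributes $\langle\pi(\g)\eta,\eta\rangle$, where $\g$ is the product of the group elements between its ends. So the final value of $Y$ is $Y_\ell(\sigma)$. At each stage $Y$ is bounded and square integrable for $\tau\otimes{\rm Tr}$. We follow the quantity
\[
Q=\|\E\,YY^*\|_2=\big(\E\|Y^*Y'\|_2^2\big)^{1/2},
\]
where $Y'$ is an independent copy of $Y$. Initially $Q\le1$.

Left multiplication by a non-random contraction does not increase $Q$. Neither does right multiplication by any contraction, since it decreases $YY^*$. Thus (3), (5) and the group unitaries do not increase $Q$, and (2) multiplies it by at most $16$.

The operations in (4) apply the map $\eta^*\Delta(\cdot)\eta$ to $Y^*Y'$ and to $YY^*$ respectively. This map is the Fourier multiplier by $\langle\pi(\g)\eta,\eta\rangle$, so again $Q$ does not increase.

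Finally, a new letter $x$ is independent of $Y$. The new value of $\E\,YY^*$ is therefore dominated by
\[
\E\,\Delta_L(x)^*(\E\,YY^*)\Delta_L(x).
\]
So $Q$ does not increase. If $L\ne\emptyset$, the bimodule $L^2(N\ovt\mathcal B(\KK^{\otimes L}))$ is gapped, because conjugation by $\Delta_L(u_\g)$ has $\pi$ as a tensor factor. In that case Lemma \ref{lem:letters} shows that $Q$ is multiplied by at most $2/3$.

If $q_L$ cuts are crossed by left lines, then at the end
\[
\E\|Y_\ell(\sigma)\|_2^2=\tau(\E\,YY^*)\le Q\le16^m(2/3)^{2Tq_L}.
\]
Following $\|\E\,Y^*Y\|_2$ instead gives the same bound for right lines. One of the two kinds crosses at least $q/2\ge m/16$ cuts. As $\|\Phi_\ell(\sigma)\|_2\le\|Y_\ell(\sigma)\|_2$, we obtain \eqref{eq:term}.
\end{proof}

\section{Deformation/rigidity arguments}

Write $A=L^\infty(Y,\nu)$. For a finite partition of unity $\mathcal P\subset A$ and a symmetric random element $r\in\NN$, consider on $L^2(Y\times Y)$ the operators
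\[
\mathsf U_0=\sum_{p\in\mathcal P}p\otimes p,\qquad\mathsf R_0=\E\,(\Ad r\otimes\Ad r).
\]
The next lemma is a form of the argument of Ozawa and Popa \cite{OP10a,OP10b} for weakly compact normalizers; compare \cite{Si11,PV14}.

\begin{lem}\label{lem:partition}
If $A\not\preceq B$, then $\|\mathsf U_0\mathsf R_0\mathsf U_0\|<1$ for some $\mathcal P$ and $r$.
\end{lem}

\begin{proof}
Suppose not. Take finer and finer partitions, and lazy random walks on larger and larger finite subsets of $\NN$. Squaring the moduli of almost invariant unit vectors, we obtain a net of probability densities $f_i$ on $Y\times Y$ which is asymptotically $\NN$-invariant in $L^1$, and satisfies $\int|a\otimes1-1\otimes a|^2f_i\to0$ for $a\in A$.

The algebra $A$ is diffuse and $\NN$ acts ergodically on it. Hence projections of $A$ with equal trace are conjugate under $\NN$, and $\tau$ is the only $\NN$-invariant state on $A$. The first marginals of the $f_i$ therefore tend weakly to $1$. After taking convex combinations they do so in $L^1$. Divide $f_i$ by the maximum of $1$ and its first marginal, and let $\eta_i$ be the square root.

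We view $\eta_i$ in $L^2\widetilde M\otimes L^2A$, with $\widetilde M$, $\alpha_t$ and $\delta_t$ acting on the first leg. For $z\in\widetilde M$, the norms $\|z\alpha_t(\eta_i)\|$ and $\|\alpha_t(\eta_i)z\|$ are at most $\|z\|_2$ and converge to it.

Put $\xi_i=\delta_t(\eta_i)$ and $\mathcal F=L^2(Z)\ominus\C$. Let $\rho_i$ be the density of the vector functional of $\xi_i$ on $\mathcal B(\mathcal F)\ovt M$, the commutant of the right action of $M$ on $L^2\widetilde M\ominus L^2M$. For $s\in\NN$ we have
\[
\limsup_i\|(\Ad s\otimes\Ad s)\xi_i-\xi_i\|\le2\|\alpha_t(s)-s\|_2.
\]
By the Powers--St{\o}rmer inequality,
\[
\limsup_i\|s\rho_i^{1/2}s^*-\rho_i^{1/2}\|_2\le2\|\alpha_t(s)-s\|_2^{1/2}.
\]
Also $\|z\rho_i^{1/2}\|_2=\|z\xi_i\|\le\|z\|_2$ for $z\in M$.

The representation of $\G$ on $\mathcal F$ is contained in $\bigoplus_{k\ge1}\pi^{\otimes k}$, so $L^2(\mathcal B(\mathcal F)\ovt M)$ is gapped. With $(s,x)$ given by Lemma \ref{lem:letters} for $\eps$, we get
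\[
\tfrac13\limsup_i\|\xi_i\|\le2\eps+2\max_s\|\alpha_t(s)-s\|_2^{1/2}.
\]
Hence $\limsup_i\|\xi_i\|\to0$ as $t\to0$.

For $a\in\UU(A)$ we have $\|(a\otimes1-1\otimes a)\eta_i\|\to0$. Applying $\alpha_t$ to this relation and using \eqref{eq:trans} gives
\[
\|\alpha_t(a)-a\|_2=\lim_i\|(\alpha_t(a)-a)\alpha_t(\eta_i)\|\le2\sqrt2\limsup_i\|\xi_i\|.
\]
So $\UU(A)$ is rigid, contrary to Theorem \ref{thm:rigid}.
\end{proof}

\begin{thm}\label{thm:tech}
If $B\subset M$ is ultracontractive from below, then every regular abelian von Neumann subalgebra $A\subset M$ satisfies $A\preceq B$.
\end{thm}

\begin{proof}
Assume that $A\not\preceq B$. We work in $M_{\R^3}$, with the unit vectors
\[
o=\tfrac1{\sqrt2}(1,0,1),\qquad u=\tfrac1{\sqrt3}(\sqrt2,1,0),\qquad u'=\tfrac1{\sqrt3}(0,1,\sqrt2).
\]
We identify $\widetilde M$ with $M_{\R o}$, and let $E_o$ be the expectation onto it. Since $\langle u,o\rangle=\langle u',o\rangle=1/\sqrt3$ and $\langle u,u'\rangle=1/3$, the fields $X_u$ and $X_{u'}$ are conditionally independent and identically distributed given $X_o$.

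\emph{Step 1: Constants.}
Let $\delta=10^{-4}$. Take $(s,x)$ from Lemma \ref{lem:letters} with $\|s-x\|_2\le\delta/800$, and let $D$ be as in Section 3. Take $\mathcal P$ and $r$ from Lemma \ref{lem:partition}, and put $\vartheta=\|\mathsf U_0\mathsf R_0\mathsf U_0\|<1$. Choose an integer $L$, and then $0<\eps\le1/800$, such that
\[
\vartheta^L\le(2D^2)^{-2},\qquad(1-\eps)^L\ge1-\delta .
\]
Since $b$ is unbounded, we can choose $\g_0$ with $t=1/\|b(\g_0)\|$ so small, and $\Psi$ so close to the identity, that $\alpha=\alpha_t$ satisfies $\max_s\|\alpha(s)-s\|_2\le\delta/800$ and
\begin{equation}\label{eq:close}
\operatorname{Re}\E\sum_{p,p'\in\mathcal P}\tau\big(\alpha(prp')\Psi(prp')^*\big)\ge1-\eps^2 .
\end{equation}
Put $\eta=tb(\g_0)$, a unit vector.

\emph{Step 2: Random partitions.}
Let $r_1,\dots,r_k$ be independent copies of $r$. For $I=(p_0,\dots,p_k)\in\mathcal P^{k+1}$ put
\[
v_I=p_0r_1p_1\cdots r_kp_k,\qquad p_I=v_Iv_I^*.
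\]
The $p_I$ form a partition of unity in $A$, and
\[
\E\sum_I\tau(p_I)^2=\langle(\mathsf U_0\mathsf R_0\mathsf U_0)^k1,1\rangle\le\vartheta^k.
\]
Let $c=\sum_I\pm\Psi(p_I)$, with independent uniform signs. This is a random self-adjoint contraction. For $y\ge0$, the Cauchy--Schwarz inequality gives $\|E_B(yu_\g^*)\|\le\|E_B(y)\|$. Therefore
\begin{equation}\label{eq:small}
\E\|E_B(cu_\g^*)\|_2^2\le C_\Psi^2\vartheta^k\qquad(\g\in\G).
\end{equation}

Next put $d_k=\E\sum_I\alpha(v_I)\Psi(v_I)^*\in\widetilde M$. Let $\HH$ be the Stinespring bimodule obtained from $L^2\widetilde M\odot M$ with the inner product
\[
\langle\xi\otimes y,\xi'\otimes y'\rangle=\langle\xi\Psi(yy'^*),\xi'\rangle.
\]
The map $V\xi=\xi\otimes1$ is a contraction, with $V^*(\xi\otimes y)=\xi\Psi(y)$. On $\HH$ define
\[
\mathsf U\xi=\sum_{p\in\mathcal P}\alpha(p)\xi p,\qquad\mathsf R\xi=\E\,\alpha(r)\xi r^*,\qquad\mathsf K=\mathsf{URU}.
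\]
Then $\mathsf K$ is a self-adjoint contraction and $d_k=V^*\mathsf K^kV1$.

Let $\omega=V^*1_{(1-\eps,1]}(\mathsf K)V1$. By \eqref{eq:close} we have $\langle\mathsf KV1,V1\rangle\ge1-\eps^2$, so $\langle\omega,1\rangle\ge1-\eps$. As $\|\omega\|_2\le1$, it follows that $\|\omega-1\|_2\le1/20$. By Lemma \ref{lem:moment}, for every $\zeta\in L^2(M_{\R^3})$,
\begin{equation}\label{eq:dk}
\langle\omega,\zeta\rangle\ne0\ \Longrightarrow\ |\langle d_k,\zeta\rangle|>(1-\eps)^k\text{ for infinitely many }k .
\end{equation}

\emph{Step 3: A transfer operator.}
On $L^2(M_{\R^3})$ define the self-adjoint contraction $\mathsf T\xi=\E\,\alpha(s)\xi x^*$, and let $\Pi=1_{(1-\delta,1]}(\mathsf T)$. Since $\langle\mathsf T1,1\rangle\ge1-\delta/400$, we have $\|\Pi1-1\|_2\le1/20$. So $\xi_0=\Pi\omega$ satisfies $\|\xi_0\|_2\le1$ and $\|\xi_0-1\|_2\le1/10$.

Put $F=\sin(X_u(\eta))u_{\g_0}$. A Gaussian integration gives
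\[
|\tau(\alpha(u_{\g_0})F^*)|=\Big|\int e^{iX_o(\eta)}\sin X_u(\eta)\Big|=e^{-1}\sinh(1/\sqrt3)>\tfrac15 .
\]
Hence $\langle\alpha(u_{\g_0})\xi_0F^*,\xi_0\rangle\ne0$. The span of $\NN$ is weakly dense in $M$, so there is $v\in\NN$ with $\langle\alpha(v)\xi_0F^*,\xi_0\rangle>0$. The self-adjoint contraction
\[
\mathsf S\xi=\tfrac12\big(\alpha(v)\xi F^*+\alpha(v^*)\xi F\big)
\]
then satisfies $\langle\Pi\omega,\mathsf S\xi_0\rangle\ne0$.

By Lemma \ref{lem:moment} we can fix $T\ge2000$ with $|\langle\mathsf S\mathsf T^T\omega,\xi_0\rangle|>(1-\delta)^T$. Set $\mathsf L=\mathsf T^T\mathsf S\mathsf T^T$. Then
\[
\|\mathsf L\omega\|_2\ge(1-\delta)^T\|\Pi\mathsf S\mathsf T^T\omega\|_2>(1-\delta)^{2T}.
\]
Thus the projection $\zeta$ of $\omega$ onto the spectral subspace $\{|\mathsf L|>(1-\delta)^{2T}\}$ is non-zero.

Let $k$ be a large integer provided by \eqref{eq:dk} for this $\zeta$. Let $m$ be the largest even integer such that $n=2Tm\le k/L$. Then $k/L<n+4T$, and since $m$ is even,
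\begin{equation}\label{eq:lower}
\langle\mathsf L^md_k,d_k\rangle\ge(1-\delta)^n|\langle d_k,\zeta\rangle|^2\ge(1-\delta)^{3n+8T}.
\end{equation}

\emph{Step 4: H\"older's inequality.}
We can write $\mathsf L^m\xi=\E\,\alpha(g)\xi W^*$, where $g\in\NN$ is random and $W$ is a product of $m$ blocks. Each block consists of $T$ letters, then $F$ or $F^*$, then $T$ letters. Put $W^\circ=E_o(W)$.

Let $(v_I,p_I,c)$ and $(v'_J,p'_J,c')$ be independent copies of the objects of Step 2, independent of $(g,W)$. Then
\[
\langle\mathsf L^md_k,d_k\rangle=\E\sum_{I,J}\big\langle\alpha(v_I^*gv'_J),\ \Psi(v_I)^*W^\circ\Psi(v'_J)\big\rangle .
\]
Because $A$ is abelian, each $v_I^*gv'_J$ is a partial isometry. Consequently
\[
\sum_{I,J}\|v_I^*gv'_J\|_{4/3}^{4/3}=\sum_{I,J}\tau(p_Igp'_Jg^*)=1.
\]
We have $\Psi(v_I)\Psi(v_I)^*\le\Psi(p_I)$, and $\tau(yzyz)$ is increasing in each of $y,z\ge0$. H\"older's inequality therefore gives
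\begin{equation}\label{eq:holder}
\begin{split}
\langle\mathsf L^md_k,d_k\rangle^4&\le\E\sum_{I,J}\|\Psi(v_I)^*W^\circ\Psi(v'_J)\|_4^4\\
&\le\E\sum_{I,J}\tau\big((\Psi(p_I)W^\circ\Psi(p'_J)W^{\circ*})^2\big)=\E\,|W^\circ c'W^{\circ*}|_c^2 .
\end{split}
\end{equation}
Here
\[
|y|_c^2=\E_c\langle cyc,y\rangle=\E\sum_I\|\Psi(p_I)^{1/2}y\Psi(p_I)^{1/2}\|_2^2.
\]
This defines a seminorm, which is dominated by $\|\cdot\|_2$. It is contracted by $E_o$, since $E_o$ commutes with the positive operator $y\mapsto\E_c\,cyc$.

\emph{Step 5: The upper bound.}
Condition on the choices between $F$ and $F^*$. Let $W'$ be the word $W$ with $X_u$ replaced by $X_{u'}$. By conditional independence,
\[
W^\circ c'W^{\circ*}=E_o(Wc'W'^*).
\]
Write $\sin X_u(\eta)=f^{(1)}+f^{(2)}$, where
\[
f^{(2)}=E^{(1)}(\sin X_u(\eta))=e^{-1/3}\sin(X_2(\eta)/\sqrt3).
\]
Both summands are markers, and $E^{(j)}(f^{(j)})=0$. Accordingly $W=\sum_\Sigma W_\Sigma$, over the subsets $\Sigma\subset\{1,\dots,m\}$, where $W_\Sigma$ has $f^{(1)}$ at the indices in $\Sigma$ and $f^{(2)}$ at the others.

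Put $\beta=(8e^4)^m(2/3)^{n/32}$, which is at most $1$. By \eqref{eq:small} and $k\ge Ln$, both $c$ and $c'$ satisfy the hypothesis of Lemma \ref{lem:decay} with $C=C_\Psi$.

Suppose that $|\Sigma|\ge m/2$. The contraction $c'W'^*cW'c'$ does not involve $X_1$, so
\begin{align*}
\E\,|E_o(W_\Sigma c'W'^*)|_c^2&\le\E\,\tau(W_\Sigma^*cW_\Sigma\cdot c'W'^*cW'c')\\
&\le\E\|E^{(1)}(W_\Sigma^*cW_\Sigma)\|_2\le\beta .
\end{align*}
Suppose that $|\Sigma|<m/2$. We have $E_o=E_oE^{(2)}$, and Lemma \ref{lem:decay} applies to the adjoint words because $x^*$ has the law of $x$. So
\[
\E\,|E_o(W_\Sigma c'W'^*)|_c^2\le\E\|E^{(2)}(W_\Sigma c'W'^*)\|_2^2\le\beta^2\le\beta .
\]
Summing over $\Sigma$ by Minkowski's inequality, and using \eqref{eq:lower}, \eqref{eq:holder} and $T\ge2000$, we obtain
\[
(1-\delta)^{12n+32T}\le4^m\beta=(32e^4)^{n/2T}(2/3)^{n/32}\le e^{-n/100}.
\]
Since $\delta=10^{-4}$, $T$ is fixed and $n$ can be arbitrarily large, this is a contradiction.
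\end{proof}

\section{Group-measure space decompositions for arbitrary actions}

In this section we make no approximation assumption on $B\subset M$. For single unitaries, results like the next lemma go back to \cite[Theorem 4.1]{Pe10}, \cite[Theorem 3.2]{CP13} and \cite{Io12a}. We need a version for families whose members may have small support.

\begin{lem}\label{lem:tight}
Suppose that $A\not\preceq B$. Let $\mathcal X$ be a rigid set of countable families $x=(x_h)$, where $x_h=a_hv_h$ with $a_h\in A$ and $v_h\in\NN$, and where $\sum x_h^*x_h\le1$ and $\sum x_hx_h^*\le1$. Then $\mathcal X$ is tight.
\end{lem}

\begin{proof}
Identify $L^2\widetilde M$ with $L^2(Z)\otimes L^2M$ by $fy\mapsto f\otimes y$. Let $\HH$ be a Hilbert space ultrapower of $L^2\widetilde M\otimes\ell^2$. On $\HH$, let $e_\G$ be the supremum of the $P_F$ with $F$ finite, and let $e_Z$ be the supremum of the finite rank projections of $L^2(Z)$.

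A sequence in $\mathcal X$ defines a vector $x\in\HH$, and we must show that $x'=(1-e_\G)x$ vanishes. For $\xi\in\widetilde M$, both $x\xi$ and $\xi x$ have norm at most $\|\xi\|_2$.

Right multiplication by finite Fourier sums commutes with $e_\G$. So the functional $y\mapsto\langle x'y,x'\rangle$ on $M_0$ is positive and dominated by $\tau$. It equals $\tau(d^2\,\cdot)$ for some $d\in M$ with $0\le d\le1$, and by density
\[
\|(1-e_\G)(x\xi)\|=\|d\xi\|_2\qquad(\xi\in\widetilde M).
\]
If $E_M(\xi)=0$, then $e_Z(x\xi)=e_\G(x\xi)$. Indeed, by density and right $M_0$-modularity we may take $\xi=f\in L^\infty(Z)$ of mean zero. The Fourier mode $\g$ of $xf$ then has $L^2(Z)$-component $\g\cdot f$, which tends weakly to $0$ as $\g\to\infty$.

We claim that $x'=0$ provided that
\begin{equation}\label{eq:crit}
\lim_{t\to0}\sup_{a\in\UU(A)}\|(1-e_Z)(x\alpha_t(a))\|=0 .
\end{equation}
Applying $1-E_M$ in \eqref{eq:crit} shows that $d$ belongs to
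\[
\mathcal J=\Big\{y\in M:\lim_{t\to0}\sup_{a\in\UU(A)}\|y\delta_t(a)\|_2=0\Big\}.
\]
This is a $\|\cdot\|_2$-closed left ideal. It is also right $\NN$-invariant, because
\[
\|v\delta_t(a)v^*-\delta_t(vav^*)\|_2\le2\|\alpha_t(v)-v\|_2\qquad(v\in\NN).
\]
So it is a two-sided ideal of the factor $M$. By Theorem \ref{thm:rigid} and \eqref{eq:trans}, $1\notin\mathcal J$. Hence $d=0$, which proves the claim.

If all $v_h=1$, then $\|x\alpha_t(a)-\alpha_t(a)x\|\le2\|\alpha_t(x)-x\|$. As $\alpha_t(a)x\in e_Z\HH$, we obtain \eqref{eq:crit}. This proves the lemma for families in $A$.

In general we may assume that $a_h\ge0$. For $a\in(A)_1$ put $y(a)=(a_hv_hav_h^*)_h$. When $a\ge0$ we have $y(a)_h=|(x_ha)^*|$, so these families form a rigid set by the Powers--St{\o}rmer inequality. By linearity the same is true for each fixed $a\in(A)_1$. By the first case they form a tight set, and so $(\alpha_t(y(a)_h)v_h)_h\in e_Z\HH$.

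For unitary $a$, the identity $x_ha=y(a)_hv_h$ gives
\begin{align*}
\|x\alpha_t(a)-(\alpha_t(y(a)_h)v_h)_h\|&\le\|\alpha_t(x)-x\|+\|(\alpha_t(a_h)(\alpha_t(v_h)-v_h))_h\|\\
&\le2\|\alpha_t(x)-x\|+\|\alpha_t(y(1))-y(1)\|.
\end{align*}
This implies \eqref{eq:crit}.
\end{proof}

The next two lemmas concern the word
\[
\mathsf w_{ijkl}(y)=y_jy_i^{-1}y_ky_j^{-1}y_ly_k^{-1}y_iy_l^{-1}.
\]

\begin{lem}\label{lem:oct}
Let $y_1,\dots,y_N$ be unitaries in a tracial von Neumann algebra. If $Q$ is an abelian subalgebra with $\|E_Q(y_i)\|_2\ge\delta$ for all $i$, then
\[
N^{-4}\sum_{i,j,k,l}\tau(\mathsf w_{ijkl}(y))\ge\delta^{16}.
\]
\end{lem}

\begin{proof}
The left side is $\|S\|_4^4$, computed with ${\rm Tr}\otimes\tau$, for the self-adjoint matrix $S_{ij}=y_jy_i^*/N$. Let $a_i=E_Q(y_i)$, and let $\zeta$ be the column $(a_i^*/\sqrt N)_i$. Then $\|\zeta\zeta^*\|_{4/3}\le1$. Since $a_i$ commutes with $a_j^*$,
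\[
\|S\|_4\ge\tau(\zeta^*S\zeta)=\frac1{N^2}\sum_{i,j}\tau(a_iy_jy_i^*a_j^*)=\Big\|\frac1N\sum_ja_j^*y_j\Big\|_2^2\ge\delta^4 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:nooct}
Let $w_1,w_2,\dots\in\G$ be distinct, with $\|b(w_i)\|\le C$. Let $s\in\G$ satisfy $\|b(s)\|>16C$, and put $g_i=w_isw_i^{-1}$. Then the proportion of $(i,j,k,l)\in\{1,\dots,N\}^4$ with $\mathsf w_{ijkl}(g)=e$ tends to $0$.
\end{lem}

\begin{proof}
Up to conjugation the relation reads $sh_1s^{-1}h_2s\cdots s^{-1}h_8=e$. Each $h_p$ has the form $w_i^{-1}w_j$ for two of the four indices, so $\|b(h_p)\|\le2C$. For a finite set $F$, the proportion of quadruples with $h_p\in F$ is at most $|F|/N$. If the lemma fails, there is therefore a sequence of such relations in which every $h_p\to\infty$.

Pass to a subsequence along which each subword $h_ps^{\pm1}\cdots h_q$ is either constant or tends to infinity. The subword with $p=1$ and $q=8$ is constant. Take a shortest constant one, say $h=h_ps'h_{p+1}\cdots h_q$ with $s'=s^{\pm1}$. Necessarily $q>p$.

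Expand $b(h)$ by the cocycle identity and take the inner product with $\pi(h_p)b(s')$. The left side tends to $0$, because $\pi$ is $C_0$. On the right side, the letter $s'$ contributes $\|b(s)\|^2$. Every other occurrence $s''$ of $s^{\pm1}$ contributes a term
\[
\langle\pi(s'h_{p+1}\cdots h_r)b(s''),b(s')\rangle,
\]
which tends to $0$ by minimality. The letters $h_r$ contribute at most $16C\|b(s)\|$ in absolute value. Hence $\|b(s)\|\le16C$, a contradiction.
\end{proof}

\begin{thm}\label{thm:gmstech}
Suppose that $B$ is abelian and that $\G$ does not have the Haagerup property. If $M=A\rtimes\Lambda$ for a trace preserving action of a countable group on an abelian algebra $A$, then $A\preceq B$.
\end{thm}

\begin{proof}
Assume that $A\not\preceq B$. Let $v_h$, $h\in\Lambda$, be the canonical unitaries, and write $u_g=\sum_hx_{g,h}$ with $x_{g,h}\in Av_h$. Then $\sum_hx_{g,h}^*x_{g,h}=\sum_hx_{g,h}x_{g,h}^*=1$.

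As in \cite{PV10}, define the trace preserving embedding $\Delta:M\to M\ovt M$ by $\Delta(av_h)=av_h\otimes v_h$. The functions
\begin{align*}
\psi_t(g)&=\|(\alpha_t\otimes\id)\Delta(u_g)-\Delta(u_g)\|_2^2+\|(\id\otimes\alpha_t)\Delta(u_g)-\Delta(u_g)\|_2^2\\
&=\sum_h\|\alpha_t(x_{g,h})-x_{g,h}\|_2^2+\sum_h\|x_{g,h}\|_2^2\,\|\alpha_t(v_h)-v_h\|_2^2
\end{align*}
are conditionally negative definite on $\G$, and decrease pointwise to $0$ as $t\downarrow0$. Choose $t_k\downarrow0$ such that
\[
\psi=\|b(\cdot)\|^2+\sum_k2^k\psi_{t_k}
\]
is finite everywhere. Since $\G$ does not have the Haagerup property, $\psi$ is bounded on a sequence of distinct elements $w_i$. Choose $s$, and define $g_i=w_isw_i^{-1}$, as in Lemma \ref{lem:nooct}. As $\psi^{1/2}$ is symmetric and subadditive, $\psi$ is bounded on the $g_i$. Therefore $\sup_i\psi_t(g_i)\to0$ as $t\to0$.

It follows that the families $(x_{g_i,h})_h$ and $(\|x_{g_i,h}\|_2v_h)_h$ form a rigid set. By Lemma \ref{lem:tight} this set is tight. So there is a finite $F\subset\G$ with
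\[
\|(P_F\otimes P_F)\Delta(u_{g_i})\|_2\ge\tfrac12\quad\text{for all }i.
\]
After passing to a subsequence, we find $\g,\g'\in F$ such that the unitaries $y_i=\Delta(u_{g_i})(u_\g\otimes u_{\g'})^*$ satisfy $\|E_{B\ovt B}(y_i)\|_2\ge1/(2|F|)$.

Now $\tau(\mathsf w_{ijkl}(y))$ equals $1$ if $\mathsf w_{ijkl}(g)=e$, and $0$ otherwise. Since $B\ovt B$ is abelian, Lemmas \ref{lem:oct} and \ref{lem:nooct} contradict each other.
\end{proof}

\section{Proofs of Theorems \ref{thm:cartan}, \ref{thm:nocartan}, and \ref{thm:gms}}

We use Popa's criterion \cite[Theorem A.1]{Po06a}: if $A$ and $B$ are Cartan subalgebras of a II$_1$ factor and $A\preceq B$, then they are unitarily conjugate.

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
By Example \ref{ex:wc} and Theorem \ref{thm:tech}, every Cartan subalgebra $A$ satisfies $A\preceq L^\infty(X)$. Popa's criterion finishes the proof.
\end{proof}

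\begin{proof}[Proof of Theorem \ref{thm:nocartan}]
Theorem \ref{thm:tech} with $B=\C$ shows that every regular abelian subalgebra of $L\G$ has a minimal projection. With $B=R$, it shows that a Cartan subalgebra $A$ of $R\ovt L\G$ satisfies $A\preceq R$. Passing to relative commutants reverses $\preceq$ \cite[Lemma 3.5]{Va08}, so $L\G\preceq A$. This is impossible, since $L\G$ is of type II$_1$ and $A$ is abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gms}]
By Theorem \ref{thm:gmstech}, every group-measure space Cartan subalgebra $A$ satisfies $A\preceq L^\infty(X)$, and Popa's criterion applies. The statement on orbit equivalence then follows from \cite{Si55}.
\end{proof}

\begin{thebibliography}{OP10b}

\bibitem[BF84]{BF84} G. Battle and P. Federbush, \emph{A note on cluster expansions, tree graph identities, extra $1/N!$ factors}, Lett. Math. Phys. 8 (1984).

\bibitem[Be90]{Be90} M. B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. 100 (1990).

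\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[CP13]{CP13} I. Chifan and J. Peterson, \emph{Some unique group-measure space decomposition results}, Duke Math. J. 162 (2013).

\bibitem[GJS73]{GJS73} J. Glimm, A. Jaffe and T. Spencer, \emph{The particle structure of the weakly coupled $P(\varphi)_2$ model and other applications of high temperature expansions}, Lecture Notes in Physics 25, Springer, 1973.

\bibitem[Go01]{Go01} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).

\bibitem[Io12a]{Io12a} A. Ioana, \emph{Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. 22 (2012).

\bibitem[Io12b]{Io12b} A. Ioana, \emph{Compact actions and uniqueness of the group measure space decomposition of {\rm II}$_1$ factors}, J. Funct. Anal. 262 (2012).

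\bibitem[Io15]{Io15} A. Ioana, \emph{Cartan subalgebras of amalgamated free product {\rm II}$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[OP10a]{OP10a} N. Ozawa and S. Popa, \emph{On a class of {\rm II}$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem[OP10b]{OP10b} N. Ozawa and S. Popa, \emph{On a class of {\rm II}$_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. 132 (2010).

\bibitem[Pe10]{Pe10} J. Peterson, \emph{Examples of group actions which are virtually $W^*$-superrigid}, arXiv preprint, 2010.

\bibitem[PS12]{PS12} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem[Po06a]{Po06a} S. Popa, \emph{On a class of type {\rm II}$_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006).

\bibitem[Po06b]{Po06b} S. Popa, \emph{Strong rigidity of {\rm II}$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

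\bibitem[PV10]{PV10} S. Popa and S. Vaes, \emph{Group measure space decomposition of {\rm II}$_1$ factors and $W^*$-superrigidity}, Invent. Math. 182 (2010).

\bibitem[PV14]{PV14} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for {\rm II}$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014).

\bibitem[Si11]{Si11} T. Sinclair, \emph{Strong solidity of group factors from lattices in $SO(n,1)$ and $SU(n,1)$}, J. Funct. Anal. 260 (2011).

\bibitem[Si55]{Si55} I. M. Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).

\bibitem[Va08]{Va08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of {\rm II}$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Va13]{Va13} S. Vaes, \emph{One-cohomology and the uniqueness of the group measure space decomposition of a {\rm II}$_1$ factor}, Math. Ann. 355 (2013).

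\bibitem[Zh26]{Zh26} Y. Zhao, \emph{A proof of Popa's conjecture on Cartan subalgebras in Bernoulli crossed products}, arXiv:2612.20870.

\end{thebibliography}

\end{document}
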